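\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\nm}[1]{\Vert #1\Vert}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}

\title{\textsc{Uniform in Time Derivation of the Cubic NLS in $\rr^{2+1}$ at the Critical Regularity}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the defocusing mass-critical Schr\"odinger equation in $\rr^{2+1}$ from the dynamics of $N$ bosons with interaction $N^{2\beta-1}v(N^\beta x)$, for every $\beta>0$ and every condensate in $L^2(\rr^2)$. The convergence is uniform on the whole time axis. The only hypothesis on the initial states is complete condensation: no energy bound, smoothness, decay or rate is assumed. The proof rests on scale-invariant Strichartz and collapsing estimates for the exact many-body evolution, with constants independent of $N$. We also bound all moments of the number of excited particles, and justify the pair excitation approximation with error $N^{-1/2+\eta}$.
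\end{abstract}

\section{Introduction}

Consider $N$ bosons in the plane, whose wave function $\Psi_{N,t}=e^{-itH_N}\Psi_N\in L^2_s(\rr^{2N})$ evolves under the Hamiltonian
\begin{align}\label{HN}
H_N=-\sum_{j=1}^N\Delta_{x_j}+\frac1N\sum_{i<j}v_\ell(x_i-x_j),\qquad v_\ell(x)=\ell^{-2}v(x/\ell).
\end{align}
The factor $1/N$ is the mean-field scaling and $\ell$ is the range of the interaction, customarily taken to be $N^{-\beta}$. If almost all particles initially occupy one state $u_0$, then for large $N$ and small $\ell$ they are expected to follow the cubic nonlinear Schr\"odinger equation (NLS)
\begin{align}\label{NLS}
i\partial_tu=-\Delta u+g|u|^2u,\qquad g=\int v .
\end{align}

Scaling plays a special role in two dimensions. A dilation turns \eqref{HN} into $\ell^{-2}$ times the same Hamiltonian with $\ell=1$, so no value of $\beta$ is distinguished. Dilations are also a symmetry of \eqref{NLS}, whose critical space is $L^2(\rr^2)$. Dodson \cite{Dodson} proved that, for $g>0$, every $u_0\in L^2(\rr^2)$ has a global solution
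\begin{align}\label{dodson}
u\in C(\rr;L^2(\rr^2))\cap L^4(\rr\times\rr^2).
\end{align}
Thus the effective equation is under control for every quantum state and for all time. We show that it describes the many-body system in the same generality.

The first derivation of \eqref{NLS} is due to Kirkpatrick, Schlein and Staffilani \cite{KSS}, for a restricted range of $\beta$ and bounded energy per particle. Jeblick, Leopold and Pickl \cite{JLP} reached all $\beta>0$, as well as the exponential Gross--Pitaevskii scaling. They assume that $u_t\in H^3$ and that the energy per particle converges to the NLS energy. Norm approximations, allowing attractive interactions, were obtained in \cite{NN,BDN}. Most recently, Reichmann \cite{Reichmann} treated all $\beta>0$ and $\ell=e^{-N^\kappa}$ with $\kappa<1/4$, for localized $H^4$ condensates whose excitations have bounded kinetic energy. These results concern bounded time intervals, and they control the singular interaction by the kinetic energy, which is not available for $L^2$ data. In three dimensions, rates for $H^1$ data are proved in \cite{CH}, and estimates uniform in time for regular data in \cite{DL,NRS}. For a fixed Coulomb potential, $L^2$ data were treated in \cite{FKS} by means of Kato smoothing for the free flow.

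A second line of work controls the interaction by dispersion. Grillakis, Machedon and Margetis \cite{GMM} corrected the coherent state approximation of \cite{Hepp,GV,RS} by pair excitations. Grillakis and Machedon \cite{GM} then studied the time-dependent Hartree--Fock--Bogoliubov (TDHFB) equations through Strichartz estimates and collapsing estimates in the spirit of \cite{KM}. Our starting point is the work of Chong \cite{Chong}, who proved such estimates for the TDHFB equations in $\rr^{1+1}$, uniformly in $N$, for every $\beta>0$ and just above $L^2$. His aim was a step toward showing that short scale correlations do not affect the effective dynamics in low dimensions, and he left the plane open.

In this article we prove estimates of that type in the plane, at the critical regularity, for the many-body evolution itself. The smooth perturbation theory of Iorio and O'Carroll \cite{IO} and the $N$-body Strichartz estimates of Hong \cite{Hong} require dimension at least three and a coupling of order $N^{-2}$, because they treat all pairs as perturbations. We instead single out one or two particles and keep the interacting evolution of all the others. Only $O(N)$ interactions of size $1/N$ are then perturbations. The price is that the selected particles collide with particles whose motion is not explicit, and the dispersive estimate misses the required bound by a logarithm. Proposition \ref{key} removes this logarithm. It needs only a bound on how often the other particles meet a free test particle, provided that test particles of arbitrarily large mass are admitted. That bound closes by induction on the number of particles.

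\section{Notations and Main Statement}

\noindent\textbf{Notations}. We fix a bounded, even, compactly supported $v\geq0$ with $g=\int v>0$. Implicit constants depend only on $v$ unless stated otherwise. The $k$-particle reduced density matrix of $\Psi_{N,t}$, with trace one, is $\gamma^{(k)}_{N,t}$. Since $v_\ell$ is bounded, the Hartree equation
\begin{align}\label{hartree}
i\partial_t\varphi=-\Delta\varphi+(v_\ell*|\varphi|^2)\varphi
\end{align}
is globally well-posed in $L^2$ and conserves mass. When $\nm{\varphi_0}_2=1$, the number of excited particles is
\[
\cN_+(t)=\sum_{j=1}^N\big(1-|\varphi_t\rangle\langle\varphi_t|\big)_j .
\]

Let $\cF$ be the bosonic Fock space over $L^2(\rr^2)$, with vacuum $\Omega$, number operator $\cN$ and annihilation operators $a_x$. We often use
\[
\int\nm{a_x\Phi}^2dx=\nm{\cN^{1/2}\Phi}^2,\qquad a_xf(\cN)=f(\cN+1)a_x .
\]
For $E\subset\rr$ put $\one_E=\one_E(\cN)$. Let $\Pi_n=\one_{[0,n]}$ and $\cF_n=\Pi_n\cF$, with $\cF_{-1}=\{0\}$. The operator
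\[
\mathbb H=d\Gamma(-\Delta)+\frac1{2N}\iint v_\ell(x-y)a_x^*a_y^*a_xa_y\,dxdy
\]
equals $H_N$ on the $N$-particle sector. The Weyl operator $W_t=\exp\big(\sqrt N(a^*(\varphi_t)-a(\varphi_t))\big)$ satisfies $W_t^*a_xW_t=a_x+\sqrt N\varphi_t(x)$. Finally, $U^B(t)$ is the propagator, starting at time $0$, of the Bogoliubov Hamiltonian
\[
\cH^B=d\Gamma(-\Delta+v_\ell*|\varphi|^2)+\iint v_\ell(x-y)\Big\{\varphi(x)\overline{\varphi(y)}a_x^*a_y+\tfrac12\big(\varphi(x)\varphi(y)a_x^*a_y^*+\text{h.c.}\big)\Big\}dxdy .
\]

\noindent\textbf{Main Statement and Structure}.

\begin{thm}[Uniform in Time Derivation of the NLS in $L^2$]\label{main}
Suppose $\ell=\ell_N\to0$ and $N^{-1}\log\ell_N\to0$. Let $u_0\in L^2(\rr^2)$ and $\Psi_N\in L^2_s(\rr^{2N})$ be unit vectors such that $\langle u_0,\gamma^{(1)}_{N,0}u_0\rangle\to1$. Let $u$ be the solution \eqref{dodson} of \eqref{NLS}. Then for every $k\geq1$,
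\[
\lim_{N\to\infty}\ \sup_{t\in\rr}\ \Tr\Big|\gamma^{(k)}_{N,t}-|u_t\rangle\langle u_t|^{\otimes k}\Big|=0 .
\]
\end{thm}

\begin{remark}
The theorem covers $\ell=N^{-\beta}$ for all $\beta>0$ and $\ell=e^{-N^\kappa}$ for all $0<\kappa<1$. The $o(N)$ particles outside the condensate may be in any state whatsoever. The Gross--Pitaevskii regime, in which $|\log\ell|$ is of order $N$ and the coupling constant is renormalized \cite{JLP}, is not treated here.
\end{remark}

Theorem \ref{main} follows from a quantitative result which is invariant under scaling.

\begin{thm}[Excitations and Norm Approximation]\label{quant}
Let $N\geq1$ and $\ell>0$. Suppose $\varphi$ solves \eqref{hartree} with $\nm{\varphi_0}_2=1$ and $\nm{\varphi}_{L^4(\rr\times\rr^2)}\leq A$. Put
\[
L(t)=\log\Big(e+\ell^{-2}\min\{|t|,\nm{x\varphi_0}_2^2\}\Big),
\]
where $\nm{x\varphi_0}_2=\infty$ is allowed. Then for all $s>0$ and $t\in\rr$, as operators on $L^2_s(\rr^{2N})$,
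\begin{align}\label{moments}
e^{itH_N}\big(\cN_+(t)+L(t)\big)^se^{-itH_N}\leq C(v,A,s)\big(\cN_+(0)+L(t)\big)^s .
\end{align}
Moreover, with $\theta(t)=\frac N2\int_0^t\int(v_\ell*|\varphi|^2)|\varphi|^2$, for every $\eta>0$,
\begin{align}\label{fock}
\big\Vert e^{-it\mathbb H}W_0\Omega-e^{i\theta(t)}W_tU^B(t)\Omega\big\Vert\leq C(v,A,\eta)\,L(t)^{3/2}N^{-1/2+\eta}.
\end{align}
\end{thm}

\begin{remark}
For every normalized $\varphi_0\in L^2$, the hypothesis holds for all small $\ell$ with $A$ independent of $\ell$; see Lemma \ref{hartree-lem}. Take $\ell=N^{-\beta}$. Then product data produce $O(\log N+\log(2+|t|))$ excited particles. If $x\varphi_0\in L^2$, both estimates are uniform in time. We do not claim that the logarithms are necessary.
\end{remark}

For a small mean-field coupling, our spacetime estimates hold for all states, condensed or not.

\begin{thm}[Uniform in $N$ Strichartz and Collapsing Estimates]\label{strichartz}
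There is $\delta=\delta(v)>0$ with the following property. Replace $v$ by $\lambda v$ in \eqref{HN}, where $0<\lambda\leq\delta$. Then for all $N\geq2$, all $\ell>0$ and all unit vectors $\Psi_N\in L^2_s(\rr^{2N})$,
\[
\nm{\Psi_{N,t}}_{L^4(dtdx_1)L^2(dx_2\cdots dx_N)}+\int_\rr\langle\Psi_{N,t},v_\ell(x_1-x_2)\Psi_{N,t}\rangle\,dt\lesssim1 .
\]
\end{thm}

\begin{remark}
Theorems \ref{main} and \ref{quant} contain no smallness condition on $v$. We do not know whether the one in Theorem \ref{strichartz} can be removed.
\end{remark}

The linear estimates are proved in \S\ref{sec-hom} and \S\ref{sec-inhom}. In \S\ref{sec-app} we apply them to the fluctuation dynamics truncated to at most $\delta N$ particles, and obtain Theorem \ref{strichartz}. The truncation is removed in \S\ref{sec-full}. Theorems \ref{quant} and \ref{main} are proved in \S\ref{sec-proof}.

\section{Estimates for the Homogeneous Pair Equation}\label{sec-hom}

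This section introduces the norms and recalls the free estimates. In \S\ref{sec-hom}--\S\ref{sec-full} we take $\ell=1$, and $I=[t_0,t_1]\subset[0,\infty)$ is a bounded interval. No constant depends on its length. Functions take values in a Hilbert space, usually $\cF$, and spacetime norms are taken over $I$. Define
\[
\nm{F}_{\cC}=\operatorname*{ess\,sup}_{z\in\rr^2}\nm{F(t,x,x+z)}_{L^2(dtdx)},\qquad
\nm{F}_v=\nm{v(x-y)^{1/2}F(t,x,y)}_{L^2(dtdxdy)} .
\]
Equivalently, $\nm F_\cC$ is the supremum of $\nm{h(y-x)^{1/2}F}_{L^2}$ over bounded probability densities $h$. In particular, $\nm F_v\lesssim\nm F_\cC$.

For $0<\mu\leq1$ let $S_\mu(t)=e^{it(\mu\Delta_x+\Delta_y)}$. We use the notation
\begin{align}\label{coord}
\sigma=1+\mu,\qquad \mu'=\frac\mu\sigma,\qquad X=\frac{x+\mu y}\sigma,\qquad r=y-x .
\end{align}
Then $dxdy=dXdr$, $y=X+r/\sigma$, and $\mu\Delta_x+\Delta_y=\mu'\Delta_X+\sigma\Delta_r$. The following estimates are well known.

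\begin{prop}[Strichartz and Collapsing Estimates]\label{free}
Uniformly in $0<\mu\leq 1$,
\[
\nm{e^{it\Delta}f}_{L^4(dtdy)}\lesssim\nm f_{L^2(dy)},\qquad \nm{S_\mu(t)f}_\cC\lesssim\nm f_{L^2(dxdy)} .
\]
\end{prop}

\begin{proof}
The first bound follows from the scalar Strichartz estimate by expanding the values in an orthonormal basis and using Minkowski's inequality. For the second, discard the unitary $e^{it\mu'\Delta_X}$ and regard $f$ as a function of $r$ with Hilbert space values. In polar coordinates,
\[
(e^{it\sigma\Delta_r}f)(z)=c\int_0^\infty e^{-it\sigma k^2}\Big(\int_{S^1}e^{ikz\cdot\vartheta}\hat f(k\vartheta)\,d\vartheta\Big)d(k^2).
\]
Apply Plancherel in $t$ and Cauchy--Schwarz in $\vartheta$.
\end{proof}

Let $V(t)$, $t\in I$, be a strongly continuous family of unitaries on $\cF_n$. It will describe the particles that have not been singled out. Its \emph{test particle constant} is
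\begin{align}\label{def-e}
\ee(V)=\sup\Big\{\nm{a_yV(t)e^{it\mu\Delta_x}\Theta}_\cC:\ 0<\mu\leq1,\ \nm\Theta_{L^2(\rr^2_x;\cF_n)}\leq1\Big\}.
\end{align}
Here $x$ is the position of a free test particle, which may be entangled with the system.

\section{Estimates for the Inhomogeneous Pair Equation}\label{sec-inhom}

We now estimate the Duhamel operators
\[
D_\mu F(t)=\int_{t_0}^tS_\mu(t-s)V(t)V(s)^*F(s)\,ds,\qquad
DF(t)=\int_{t_0}^te^{i(t-s)\Delta_y}V(t)V(s)^*F(s)\,ds ,
\]
which act on $\cF_n$-valued functions of $(t,x,y)$ and $(t,y)$ respectively. As in \cite{IO}, and in the theory of planar point interactions \cite{DFT}, a collision is treated according to whether it involves one, neither or both of the particles $x,y$. The first case is the main result of the section. For a function $F$ of an additional variable $w$, put
\[
\cA F=\Pi_n\int v(y-w)\,a_w^*F(w)\,dw .
\]

\begin{prop}\label{key}
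Uniformly in $0<\mu\leq1$,
\[
\nm{D_\mu\cA F}_\cC\lesssim\ee(V)\,\nm{v(y-w)^{1/2}F}_{L^2(dtdxdydw)} .
\]
\end{prop}

\begin{proof}
\emph{Step 1: duality.} Introduce the seminorm
\[
[\Xi]^2=\int_I\iiint v(y-w)\,\nm{a_wV(s)\Xi(s,x,y)}^2\,dwdxdy\,ds .
\]
We test $D_\mu\cA F$ against $V(t)e^{it\mu'\Delta_X}h(t,r)$, where $h$ is smooth, compactly supported in $I\times\rr^2$, and has values in $L^2(dX;\cF_n)$. By Cauchy--Schwarz the pairing is at most $[\Xi]\,\nm{v^{1/2}F}_{L^2}$, where
\[
\Xi(s)=e^{is\mu'\Delta_X}\int_s^\infty e^{i(s-t)\sigma\Delta_r}h(t)\,dt .
\]
So we must show $[\Xi]\lesssim\ee(V)\int\nm{h(\cdot,z)}_{L^2(dt)}dz$. Writing $h(t,z)=\int e^{-i\tau t}\hat h(\tau,z)d\tau$, we have
\[
\Xi(s)=\int dz\int d\tau\ e^{-i\tau s}\,G_\tau(r-z)\,e^{is\mu'\Delta_X}\hat h(\tau,z),
\]
where $G_\tau$ is the kernel of $i(-\sigma\Delta-\tau+i0)^{-1}$. With $k=\sqrt{|\tau|/\sigma}$, it is given in terms of Bessel functions by
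\[
G_\tau(r)=\frac1{4\sigma}(J_0-iY_0)(k|r|)\quad(\tau>0),\qquad G_\tau(r)=\frac i{2\pi\sigma}K_0(k|r|)\quad(\tau<0).
\]
By Minkowski's inequality it suffices to treat one value of $z$. A translation in $x$ preserves $[\,\cdot\,]$ and translates both $r$ and $X$, so we may take $z=0$. It remains to prove
\begin{align}\label{key-red}
\Big[\int e^{-i\tau s}G_\tau(r)e^{is\mu'\Delta_X}\hat h(\tau)\,d\tau\Big]\lesssim\ee(V)\nm{\hat h}_{L^2(d\tau)} .
\end{align}

Both $Y_0(b)$ and $J_1(b)$ equal $\sqrt{2/(\pi b)}\,\sin(b-\pi/4)+O(b^{-3/2})$ as $b\to\infty$. The function $K_0$ decays exponentially, and the singularities of $Y_0$ and $K_0$ at the origin are logarithmic. Hence
\begin{align}\label{bessel}
q:=|Y_0-J_1|+K_0\in L^1(0,\infty).
\end{align}
Split $G_\tau$ into the principal part $\frac1{4\sigma}(J_0-iJ_1)(k|r|)$, present only for $\tau>0$, and a remainder bounded by $q(k|r|)$.

\emph{Step 2: the principal part.} Recall that
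\[
J_0(k|r|)=\frac1{2\pi}\int_{S^1}e^{ik\vartheta\cdot r}d\vartheta,\qquad
iJ_1(k|r|)=\frac1{2\pi}\int_{S^1}\frac{r\cdot\vartheta}{|r|}\,e^{ik\vartheta\cdot r}d\vartheta .
\]
Since $d\tau=2\sigma k\,dk$, the principal part contributes $\Xi_0-\sum_{j=1}^2\frac{r_j}{|r|}\Xi_j$, where
\[
\Xi_0(s)=\frac1{4\pi}\int_{\rr^2}e^{i\xi\cdot r-is\sigma|\xi|^2}e^{is\mu'\Delta_X}\hat h(\sigma|\xi|^2)\,d\xi
\]
and $\Xi_j$ has the extra factor $\xi_j/|\xi|$ in the integrand. These three functions are free waves, $\Xi_j(s)=S_\mu(s)\Xi_j(0)$, and $\nm{\Xi_j(0)}_{L^2}\lesssim\nm{\hat h}_{L^2}$ by Plancherel. Multiplication by $r_j/|r|$ does not increase $[\,\cdot\,]$, and $e^{is\mu\Delta_x}$ does not change it. We may therefore apply \eqref{def-e} for each fixed $x$, with $y$ as the test particle. This gives $[\Xi_j]\lesssim\ee(V)\nm{\hat h}_{L^2}$.

\emph{Step 3: the remainder.} Here the center of mass is the test particle. For fixed $r$ and $\tau$, definition \eqref{def-e} with parameter $\mu'$ gives
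\[
\int_I\iint v(X+r/\sigma-w)\,\big\Vert a_wV(s)\big(e^{is\mu'\Delta_X}\hat h(\tau)\big)(X)\big\Vert^2dwdX\,ds\leq g\,\ee(V)^2\nm{\hat h(\tau)}^2 .
\]
By Minkowski's inequality in $\tau$, the remainder contributes at most $C\ee(V)$ times
\[
\Big\Vert\int q(k|r|)\nm{\hat h(\tau)}\,d\tau\Big\Vert_{L^2(dr)} .
\]
Put $\rho=|r|^2$ and substitute $\tau=\pm\sigma b^2/\rho$. The last norm is then bounded by a constant times
\[
\sum_\pm\int_0^\infty q(b)\,b\,\big\Vert\rho^{-1}\hat h(\pm\sigma b^2/\rho)\big\Vert_{L^2(d\rho)}db\lesssim\nm{\hat h}_{L^2}\int_0^\infty q(b)\,db .
\]
In view of \eqref{bessel}, this proves \eqref{key-red}.
\end{proof}

For the next estimates we use the Christ--Kiselev lemma \cite{CK}: if an integral operator is bounded from $L^p(I)$ to $L^{\tilde p}(I)$, with values in Banach spaces and $p<\tilde p$, then restricting its kernel to $s<t$ multiplies the bound by at most $C(p,\tilde p)$.

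\begin{prop}\label{other}
Let $O(t)$ be operators from $\cF_n$ to a Hilbert space such that $\nm{O(t)V(t)\Phi}_{L^2(dt)}\leq c_O\nm\Phi$ for all $\Phi\in\cF_n$. Then
\begin{align}\label{other-2}
\nm{D_\mu F}_\cC\lesssim\nm F_{L^{4/3}(dtdy)L^2(dx)},\qquad\nm{D_\mu O^*F}_\cC\lesssim c_O\nm F_{L^2}.
\end{align}
For functions without the variable $x$,
\begin{align}\label{other-1}
\nm{DF}_{L^4}\lesssim\nm F_{L^{4/3}},\qquad\nm{DO^*F}_{L^4}\lesssim c_O\nm F_{L^2},\qquad\nm{D\cA F}_{L^4}\lesssim\ee(V)\nm{v^{1/2}F}_{L^2}.
\end{align}
\end{prop}

\begin{proof}
Apply $\int_Ie^{-is\Delta_y}V(s)^*(\cdot)\,ds$ to the three sources in \eqref{other-1}. By duality, the results are bounded in $L^2$ by the respective right sides. This uses the Strichartz estimate, the hypothesis on $O$, and \eqref{def-e}. Compose with the Strichartz estimate and apply the Christ--Kiselev lemma to get \eqref{other-1}; the final factor $V(t)$ does not affect the norms. The first bound in \eqref{other-2} follows in the same way from the collapsing estimate, since $4/3<2$.

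For the last bound, fix $t$ and a bounded probability density $h$. The operator $V(s)^*O(s)^*$ does not act on $x,y$, so the dual of the hypothesis on $O$ gives
\[
\nm{h(y-x)^{1/2}D_\mu O^*F(t)}_{L^2(dxdy)}^2\leq c_O^2\int_I\nm{h(y-x)^{1/2}S_\mu(t-s)F(s)}_{L^2(dxdy)}^2\,ds .
\]
Integrate in $t$ and use Proposition \ref{free}.
\end{proof}

The interaction of $x$ with $y$ does produce a logarithm. Fix $T>0$ and define
\begin{align}\label{weight}
L=\log(e+T),\qquad\omega(t)=(1+t/T)^{1/9},\qquad I_j=\{t:2^j\leq1+t/T<2^{j+1}\}\quad(j\geq0).
\end{align}

\begin{prop}\label{self}
There is $c_0=c_0(v)>0$ such that the following holds. If $0\leq c\leq c_0$, $\nm\psi_v<\infty$ and
\[
\psi=R-iD_1\big(v(x-y)(c\psi+F)\big),
\]
then $\nm\psi_v\lesssim\nm R_v+L\nm{\omega F}_v$.
\end{prop}

\begin{proof}
Conjugate by $V(t)e^{it\Delta_X/2}$, which preserves $\nm\cdot_v$. Then $iD_1v$ becomes convolution in time with $\one_{t>0}\,ie^{2it\Delta_r}v$, acting on $L^2(v(r)dr)$. Its Laplace transform at $\operatorname{Re}\zeta>0$ has, with respect to $v(r')dr'$, the kernel
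\[
\frac1{4\pi}K_0\big(|r-r'|\sqrt{-i\zeta/2}\big)=\frac1{8\pi}\log(1+1/\zeta)+O\big(1+\big|\log|r-r'|\big|\big).
\]
The error is uniform in $\zeta$, because both $K_0(\zeta)$ and $\log(1+1/\zeta)$ equal $\log_+(1/|\zeta|)+O(1)$ in the right half plane. It is thus uniformly bounded in Hilbert--Schmidt norm. By Plancherel, $iD_1v=\cS+\mathcal E$ with $\nm{\mathcal E}\lesssim1$ and
\[
\cS f(t)=\frac1{8\pi}\int_{t_0}^t\frac{1-e^{-(t-s)}}{t-s}\int v(r')f(s,r')\,dr'ds .
\]
The function $(1-e^{-|t|})/|t|=\int_0^1e^{-b|t|}db$ is positive definite, so $\operatorname{Re}\langle f,\cS f\rangle\geq0$. Pair the identity $\psi+c\cS\psi=R-c\mathcal E\psi-(\cS+\mathcal E)F$ with $\psi$. For small $c_0$ we obtain
\[
\nm\psi_v\lesssim\nm R_v+\nm F_v+\nm{\cS F}_v .
\]
Let $F_j$ be the restriction of $F$ to $I_j$, an interval of length $2^jT$. The time kernel of $\cS$ has $L^1$ norm $O(L+j)$ on $[0,2^jT]$, and $L^2$ norm $O((2^jT)^{-1/2})$ on the rest. Young's and H\"older's inequalities give
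\[
\nm{\cS F_j}_v\lesssim(L+j)\nm{F_j}_v\leq(L+j)2^{-j/9}\nm{\omega F}_v .
\]
Sum over $j$.
\end{proof}

\section{Application to the Truncated Fluctuation Equation}\label{sec-app}

The goal of this section is to close the preceding estimates for the many-body evolution with at most $\delta N$ fluctuating particles. Truncations in the particle number are a standard tool \cite{RS,NN}. We use a sharp truncation, because an annihilation operator intertwines it exactly with the next lower one. In this section and the next, $N\geq1$ is any real number and $\varphi$ solves \eqref{hartree} with $\nm{\varphi_0}_2\leq1$.

Define
\begin{gather*}
Q(x,y)=\varphi(x)\varphi(y),\qquad M(x,y)=\varphi(x)a_y+\varphi(y)a_x,\qquad P(x,y)=a_xa_y,\\
B=M+N^{-1/2}P,\qquad\Lambda=Q+N^{-1/2}B .
\end{gather*}
We regard these as maps from $\cF$ to $L^2(v(x-y)dxdy;\cF)$ and take adjoints accordingly. They are bounded on each $\cF_n$. Since $W_t^*a_xa_yW_t=N\Lambda(x,y)$, the usual computation \cite{Hepp,GV,RS} shows that $U(t)=e^{-i\theta(t)}W_t^*e^{-it\mathbb H}W_0$ satisfies
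\begin{align}\label{fluct}
i\partial_tU=\cH U,\qquad\cH=d\Gamma(-\Delta)+\tfrac12\big(Q^*P+P^*Q+B^*B\big).
\end{align}
Such equations are understood in Duhamel form, sector by sector. In this form \eqref{fluct} extends from smooth data to all data by continuity, since $v$ is bounded and $\cH$ changes $\cN$ by at most two.

Let $\cH_n=\Pi_n\cH\Pi_n$, a bounded perturbation of $d\Gamma(-\Delta)$ on $\cF_n$. Let $U_n(t)$ be its propagator starting at $t_0$. The commutation relations give the pull-through formulas
\begin{align}\label{pull}
\begin{split}
[a_y,\cH]&=-\Delta_ya_y+C_y,\\
[a_xa_y,\cH]&=-(\Delta_x+\Delta_y)a_xa_y+v(x-y)\Lambda(x,y)+C_ya_x+C_xa_y,
\end{split}
\end{align}
where
\[
C_y=\int v(y-w)\big\{a_w^*\Lambda(y,w)+\overline{\varphi(w)}B(y,w)\big\}dw .
\]

We assume that $\nu$ is an integer and that
\begin{align}\label{small}
L\leq\nu\leq\delta N,\qquad\eps=\eps(I):=\nm{\omega^2\varphi}_{L^4(I\times\rr^2)}\leq\delta,
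\end{align}
where $\delta\leq\min\{1,c_0\}$ is to be chosen. In particular $1/N\leq c_0$. Our basic norm is
\[
\Y[\Xi]=\Y_I[\Xi]=\nu^{-1}\nm{P\Xi}_v+\nu^{-1/2}\nm{a_y\Xi}_{L^4(dtdy)} .
\]
Different sectors are orthogonal, so $\Y[f(\cN)\Xi]$ is monotone in $|f|$. Put $O_0=Q$, $O_1=\nu^{-1/2}M$ and $O_2=\nu^{-1}P$. By H\"older's and Young's inequalities,
\begin{align}\label{holder}
\nm{\omega O_0\Xi}_v\lesssim\eps\sup_I\nm\Xi,\qquad\nm{\omega O_1\Xi}_v\lesssim\eps\,\Y[\omega^{-1}\Xi],\qquad\nm{O_2\Xi}_v\leq\Y[\Xi].
\end{align}
For a real function $f$ write $f_j=f(\cN+j)$. The terms of $\cH$ which change $\cN$ are $\frac12Q^*P$, $\frac12N^{-1/2}M^*P$ and their adjoints. Hence
\begin{align}\label{comm}
[f(\cN),\cH]=\sum_{i=0}^1\big(O_i^*d_iO_2-O_2^*d_iO_i\big),\qquad d_i=\frac\nu2\Big(\frac\nu N\Big)^{i/2}(f_i-f_2).
\end{align}

For $K\geq1$, call $U_n$ \emph{$K$-bounded} if $\ee(U_n)\leq K\sqrt\nu$ and $\Y[U_n\Phi_0]\leq K\nm{\Phi_0}$ for all $\Phi_0\in\cF_n$. The next lemma serves both the truncated and the full equation.

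\begin{lem}\label{step}
Assume \eqref{small} and one of the following.
\begin{itemize}
\item[\textup{(T)}] $\Phi=U_n\Phi_0$ with $1\leq n\leq\nu$, and $U_{n-1},U_{n-2}$ are $K$-bounded. Put $\chi=\tilde\chi=\one_{[0,n]}$ and $\kappa=1$.
\item[\textup{(F)}] $\Phi=U\Phi_0$ and $U_\nu$ is $K$-bounded. The function $\chi:\{0,1,\dots\}\to[0,1]$ is supported in $[0,\nu-2]$ and satisfies $|\chi(k+1)-\chi(k)|\leq\kappa/\nu$, where $\kappa\geq1$. Let $\tilde\chi$ be the indicator of the integers within distance two of its support.
\end{itemize}
Then, with $\chi=\chi(\cN)$, $\tilde\chi=\tilde\chi(\cN)$ and $m=\sup_I\nm{\tilde\chi\Phi}$,
\begin{align}\label{step-est}
\Y[\chi\Phi]\lesssim m+K\delta\,\Y[\chi\Phi]+K\kappa\eps\big(m+\Y[\omega^{-1}\tilde\chi\Phi]\big).
\end{align}
\end{lem}

\begin{proof}
Let $\psi_1=a_y\chi\Phi=\chi_1a_y\Phi$ and $\psi_2=a_xa_y\chi\Phi=\chi_2a_xa_y\Phi$. In case (F) we have $\cH\psi_j=\cH_\nu\psi_j$, so \eqref{pull} gives
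\begin{align}
(i\partial_t+\Delta_y-\cH_\nu)\psi_1&=\chi_1C_y\Phi+[\chi_1,\cH]a_y\Phi,\label{eq1}\\
(i\partial_t+\Delta_x+\Delta_y-\cH_\nu)\psi_2&=\chi_2\big(v\Lambda+C_ya_x+C_xa_y\big)\Phi+[\chi_2,\cH]a_xa_y\Phi .\label{eq2}
\end{align}
In case (T) we use $a_y\Pi_n=\Pi_{n-1}a_y$. The same equations then hold without the commutators, and with $\cH_{n-j}$ in place of $\cH_\nu$ in the equation for $\psi_j$. We apply Duhamel's formula with $V=U_\nu$ or $V=U_{n-j}$, and estimate $\nm{\psi_1}_{L^4}$ and $\nm{\psi_2}_v$. By Proposition \ref{free}, the data contribute $O(\nu^{j/2}m)$.

Put $\tilde\Y=\Y[\omega^{-1}\tilde\chi\Phi]$ and $Z=\eps(m+\tilde\Y)$. We have
\[
\chi_2\Lambda\Phi=N^{-1}\psi_2+F,\qquad F:=\chi_2(Q+N^{-1/2}M)\Phi .
\]
From \eqref{small} and \eqref{holder},
\begin{align}\label{sources}
\nm{\omega F}_v\lesssim Z,\qquad\nm{\chi_2\Lambda\Phi}_v\lesssim Z+\delta\,\Y[\chi\Phi],\qquad\nm{\omega^{-1}\chi_1B\Phi}_v\lesssim\sqrt\nu\,\tilde\Y .
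\end{align}

\emph{The terms containing $C_y$.} These are
\[
\chi_1C_y\Phi=\cA(\chi_2\Lambda\Phi)+\int v(y-w)\overline{\varphi(w)}\,\chi_1B\Phi\,dw
\]
and
\[
\chi_2C_ya_x\Phi=\cA(a_x\chi_2\Lambda\Phi)+\int v(y-w)\overline{\varphi(w)}\,a_x\chi_1B\Phi\,dw,
\]
with $\Lambda$ and $B$ evaluated at $(y,w)$. In $L^2(dx)$, the factor $a_x$ costs at most $\sqrt\nu$. By Proposition \ref{key}, \eqref{other-1} and \eqref{sources}, the terms with $\cA$ contribute $O(K\nu^{j/2}(Z+\delta\Y[\chi\Phi]))$. By Cauchy--Schwarz in $w$ and H\"older's inequality, the first integral has $L^{4/3}(dtdy)$ norm at most
\[
\nm{\omega(v*|\varphi|^2)^{1/2}}_{L^4}\nm{\omega^{-1}\chi_1B\Phi}_v\lesssim\sqrt\nu Z .
\]
Likewise, the second has norm $O(\nu Z)$ in $L^{4/3}(dtdy)L^2(dx)$. By Proposition \ref{other}, they contribute $O(\nu^{j/2}Z)$. The term with $C_xa_y$ is obtained by exchanging $x$ and $y$.

\emph{The commutators.} Use \eqref{comm} with $f(\cN)=\chi_j$, so that $|d_i|\leq\kappa$. Only the components $\tilde\chi\Phi$ enter. Writing $a^j$ for $a_y$ or $a_xa_y$, we get from \eqref{holder}
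\[
\nm{\omega^{-1}d_iO_2a^j\Phi}_{L^2}\lesssim\kappa\nu^{j/2}\tilde\Y,\qquad\nm{d_iO_ia^j\Phi}_{L^2}\lesssim\kappa\nu^{j/2}Z\qquad(i=0,1).
\]
Since $U_\nu$ is $K$-bounded, Proposition \ref{other} applies to $O=\omega O_i$ with $c_O\lesssim K\eps$, and to $O=O_2$ with $c_O\leq K$. The commutators therefore contribute $O(K\kappa\nu^{j/2}Z)$.

\emph{The remaining term} of \eqref{eq2} is $v(x-y)(N^{-1}\psi_2+F)$. Apply Proposition \ref{self} with $c=1/N$, letting $R$ be the sum of the contributions already estimated. This adds $L\nm{\omega F}_v\lesssim\nu Z$. Dividing by $\nu^{j/2}$ and summing over $j$ gives \eqref{step-est}.
\end{proof}

\begin{prop}\label{trunc}
There are $K\geq1$ and $\delta>0$, depending only on $v$, such that under \eqref{small} every $U_n$ with $n\leq\nu$ is $K$-bounded.
\end{prop}

\begin{proof}
We use induction on $n$. For $n\leq0$ all the norms vanish. Let $1\leq n\leq\nu$ and $\Phi=U_n\Phi_0$. Case (T) of Lemma \ref{step} gives
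\[
\Y[\Phi]\leq C(1+K\delta)\nm{\Phi_0}+CK\delta\,\Y[\Phi].
\]
The left side is finite, since $I$ is bounded and $\cH_n$ is a bounded perturbation of the free Hamiltonian. If $K\delta$ is below a constant depending only on $v$, we conclude that $\Y[\Phi]\leq C_1\nm{\Phi_0}$ with $C_1$ independent of $K$. Consequently, by \eqref{holder},
\begin{align}\label{LB}
\nm{\Lambda U_n\Phi_0}_v\lesssim\delta\nm{\Phi_0},\qquad\nm{BU_n\Phi_0}_v\lesssim\sqrt\nu\,\nm{\Phi_0}.
\end{align}

To bound $\ee(U_n)$, let $\Theta(t)=U_n(t)e^{it\mu\Delta_x}\Theta_0$ with $\nm{\Theta_0}=1$. Then
\[
(i\partial_t+\mu\Delta_x+\Delta_y-\cH_{n-1})\,a_y\Theta=\Pi_{n-1}C_y\Theta .
\]
The unitary $e^{it\mu\Delta_x}$ commutes with $\Lambda(y,w)$ and $B(y,w)$. Hence \eqref{LB} holds for $\Theta$, with an additional $L^2(dx)$ norm. We estimate the two parts of $C_y\Theta$ as in Lemma \ref{step}, using Propositions \ref{free}, \ref{key} and \ref{other}, and find
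\[
\nm{a_y\Theta}_\cC\lesssim\sqrt\nu+\ee(U_{n-1})\,\delta+\eps\sqrt\nu\lesssim(1+K\delta)\sqrt\nu .
\]
Thus $\ee(U_n)\leq C_2\sqrt\nu$ with $C_2$ independent of $K$. Choose $K=\max\{1,C_1,C_2\}$, and then $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strichartz}]
Both quantities are invariant under scaling, so let $\ell=1$. Apply Proposition \ref{trunc} with $\varphi=0$, $T=1$, $\nu=n=N$, and with $N/\lambda$ as the parameter called $N$ in this section. On the $N$-particle sector, $U_n$ is then the evolution in the theorem. The bound on $\Y$ gives the assertion on every $[0,t_1]$, and translation in time gives it on $\rr$.
\end{proof}

\section{Estimates for the Full Fluctuation Equation}\label{sec-full}

We have no uniform spacetime bound on the sectors with more than $\delta N$ particles. This section shows that none is needed. Fix $K$ and $\delta$ as in Proposition \ref{trunc}, and decrease $\delta$ so that the second term on the right of \eqref{step-est} can be absorbed.

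\begin{prop}\label{local}
Assume \eqref{small} and $\nu\geq500L$. Let $\Phi=U\Phi_0$ with $\nm{\Phi_0}=1$. Let $E\subset[0,\nu/2]$ be a nonempty set of integers, and let $E'$ be its $\nu/16$-neighborhood. Then
\[
\Y_I[\one_E\Phi]\lesssim\sup_I\nm{\one_{E'}\Phi}+e^{-\nu}.
\]
\end{prop}

\begin{proof}
Put $m=\sup_I\nm{\one_{E'}\Phi}$, $\kappa_j=100(j+1)^2$ and $j_*=\lfloor\nu/100\rfloor$. Let $E_0=E$, and let $E_{j+1}$ be the set of integers within distance $2+\nu/\kappa_j$ of $E_j$. Since $\nu\geq500$, we have $E_{j_*+5}\subset E'$. Apply case (F) of Lemma \ref{step} with $\chi(k)=(1-\kappa_j\nu^{-1}\operatorname{dist}(k,E_j))_+$. For $j<j_*+5$ and every subinterval $I'\subset I$, it gives
\begin{align}\label{iter}
\Y_{I'}[\one_{E_j}\Phi]\leq C\kappa_j\Big(m+\eps(I')\,\Y_{I'}[\omega^{-1}\one_{E_{j+1}}\Phi]\Big).
\end{align}

\emph{Step 1: a crude bound independent of the length of $I$.} The operator $\Pi_\nu(\cH-d\Gamma(-\Delta))$ has norm $O(\nu)$. The Strichartz estimate on unit intervals and the boundedness of $v$ therefore yield
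\[
\Y_{[t_0,t]}[\one_{E'}\Phi]\lesssim\nu(1+t)^{1/2}\leq\nu e^L\omega(t)^{9/2}\qquad(t\in I).
\]
If $\Y_{[t_0,t]}[\Xi]\leq\omega(t)^b$ for all $t\in I$ and $b\neq1$, then summation over the intervals in \eqref{weight} gives $\Y_{[t_0,t]}[\omega^{-1}\Xi]\lesssim_b\omega(t)^{\max\{b-1,0\}}$. We apply this and \eqref{iter} five times, for $j=j_*+4,\dots,j_*$. The exponent drops from $9/2$ to $0$, and each step costs $\kappa_j\lesssim\nu^2$. Hence
\begin{align}\label{crude}
\Y_I[\one_{E_{j_*}}\Phi]\lesssim\nu^{11}e^L .
\end{align}

\emph{Step 2: iteration on shrinking intervals.} Let $y_j$ be the supremum of $\Y_{I'}[\one_{E_j}\Phi]$ over the subintervals with $\eps(I')^4\leq2^{-j}$. Each of these is the union of two subintervals with $\eps^4\leq2^{-j-1}$. So \eqref{iter} implies
\[
y_j\leq C\kappa_jm+2C\kappa_j2^{-j/4}y_{j+1}.
\]
There is $c>0$ such that $\prod_{i<j}(2C\kappa_i2^{-i/4})\lesssim e^{-cj^2}$. Iterating up to $j_*$ and using \eqref{crude},
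\[
\Y_I[\one_E\Phi]=y_0\lesssim m\sum_{j\geq0}\kappa_je^{-cj^2}+e^{-cj_*^2}\nu^{11}e^L\lesssim m+e^{-\nu},
\]
because $L\leq\nu$.
\end{proof}

\begin{prop}\label{fock-mom}
Suppose $\eps([0,t])\leq A'$, and let $\cG=\min\{\cN+L,N\}$. For every $s>0$,
\[
U(t)^*\cG^sU(t)\leq C(v,A',s)\,\cG^s .
\]
\end{prop}

\begin{proof}
If $\delta N<1000L$, then $\cG$ is comparable to $N$ and there is nothing to prove. Otherwise, divide $[0,t]$ into a bounded number of intervals on which $\eps\leq\delta$ is small in terms of $v$ and $s$. It suffices to treat one such interval $I$. For a normalized solution $\Phi$, set
\[
p(\nu)=\sup_I\nm{\one_{[\nu,\infty)}\Phi}^2,\qquad p_0(\nu)=\nm{\one_{[\nu,\infty)}\Phi(t_0)}^2 .
\]
Let $500L\leq\nu\leq\delta N$. Let $f$ be $0$ on $[0,\nu/4]$, $1$ on $[\nu/3,\infty)$, and linear in between. Since $1-f$ has finite support and $\nm\Phi$ is constant,
\[
\frac d{dt}\langle\Phi,f(\cN)\Phi\rangle=-i\langle\Phi,[f(\cN),\cH]\Phi\rangle .
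\]
In \eqref{comm} we now have $|d_i|\leq12$, and only the sectors in $E=[\nu/8,\nu/2]$ enter. By \eqref{holder}, the $L^1(I)$ norm of the right side is at most $C\eps(\sup_I\nm{\one_E\Phi}+\Y[\one_E\Phi])^2$. Proposition \ref{local} then gives
\begin{align}\label{tail}
p(\nu)\leq p_0(\nu/4)+C\eps\big(p(\nu/16)+e^{-2\nu}\big).
\end{align}
Let $\Sigma$ be the sum of $\nu^sp(\nu)$ over the powers of two in $[500L,\delta N]$. Sum \eqref{tail}, using $p(\nu/16)\leq1$ in the first four terms, to obtain
\[
\Sigma\leq C_s\langle\Phi(t_0),\cG^s\Phi(t_0)\rangle+C_sL^s+C\eps16^s\,\Sigma .
\]
The last term is absorbed when $\eps$ is small. Since $\cG\geq L$ and $\sup_I\langle\Phi,\cG^s\Phi\rangle\lesssim_sL^s+\Sigma$, the claim follows.
\end{proof}

\begin{remark}\label{bog}
Replacing $N^{-1/2}$ by $0$ in $B$ and $\Lambda$ turns $\cH$ into $\cH^B$. Its interaction has norm $O(n+1)$ on $\cF_n$, so the Dyson series defines a unitary propagator $U^B$ that solves the equation sector by sector, as in \cite{GV}. This replacement only deletes terms from the proofs above. Hence Propositions \ref{local} and \ref{fock-mom} hold for $U^B$ with the same statements.
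\end{remark}

\section{The $N$-Body Equation}\label{sec-proof}

We now prove the two remaining theorems. We first record what is needed about the Hartree equation.

\begin{lem}\label{hartree-lem}
Let $\varphi$ solve \eqref{hartree} with $\nm{\varphi_0}_2=1$.
\begin{itemize}
\item[\textup{(a)}] Let $u$ be a solution of \eqref{NLS} satisfying \eqref{dodson}. There is $\eta_0(u,v)>0$ such that, if
\[
\eta:=\nm{\varphi_0-u_0}_2+\big\Vert v_\ell*|u|^2-g|u|^2\big\Vert_{L^2(\rr\times\rr^2)}\leq\eta_0,
\]
then $\nm{\varphi-u}_{L^\infty(\rr;L^2)}+\nm{\varphi-u}_{L^4(\rr\times\rr^2)}\leq C(u,v)\eta$. The second term in $\eta$ tends to $0$ as $\ell\to0$.
\item[\textup{(b)}] If $\nm\varphi_{L^4(\rr\times\rr^2)}\leq A$, $t>0$ and $T=\min\{t,\nm{x\varphi_0}_2^2\}$, then $\eps([0,t])\leq C(v,A)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) On an interval $I$, let $d$ be the norm of $\varphi-u$ in $L^\infty L^2\cap L^4$. Since $\nm{v_\ell}_1=g$, the Strichartz estimates give
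\[
d\lesssim\nm{(\varphi-u)(t_0)}_2+\big(\nm u_{L^4(I\times\rr^2)}+d\big)^2d+\eta\nm u_{L^4(I\times\rr^2)} .
\]
Divide each half line into finitely many intervals on which the $L^4$ norm of $u$ is small, and use a continuity argument on each. The last assertion holds because $|u|^2\in L^2(\rr\times\rr^2)$ and $g^{-1}v_\ell$ is an approximate identity.

(b) If $T=t$, then $\omega\leq2$ on $[0,t]$. Otherwise $T=\nm{x\varphi_0}_2^2$. The operator $\mathcal J=x+2it\nabla$ commutes with $i\partial_t+\Delta$, and
\[
\mathcal J\big((v_\ell*|\varphi|^2)\varphi\big)=(v_\ell*|\varphi|^2)\mathcal J\varphi+\big(v_\ell*(\bar\varphi\,\mathcal J\varphi-\varphi\,\overline{\mathcal J\varphi})\big)\varphi .
\]
The $L^{4/3}$ norm of the right side is $O(\nm\varphi_{L^4}^2\nm{\mathcal J\varphi}_{L^4})$. Subdivision as in (a) yields $\nm{\mathcal J\varphi}_{L^\infty L^2}^2\lesssim_AT$. The Gagliardo--Nirenberg inequality for $e^{-i|x|^2/4s}\varphi_s$ now gives $\nm{\varphi_s}_4^4\lesssim_ATs^{-2}$. Therefore
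\[
\eps([0,t])^4\lesssim_A1+\int_T^\infty(s/T)^{8/9}\,Ts^{-2}\,ds\lesssim1 .\qedhere
\]
\end{proof}

The substitution $\varphi\mapsto\ell\varphi(\ell^2t,\ell x)$, together with the corresponding unitary dilation, reduces Theorem \ref{quant} to $\ell=1$. Complex conjugation reduces it to $t>0$. In the next two subsections we fix such a $t$ and choose $T$ as in Lemma \ref{hartree-lem}(b). Then $L=L(t)$ and $\eps([0,t])\lesssim1$, where constants may now depend on $A$, $s$ and $\eta$.

\subsection{Proof of Estimate (\ref{moments})}

The estimate is trivial if $L>N$, so let $L\leq N$. Projecting a coherent state onto the $N$-particle sector loses a factor $N^{1/4}$. We avoid this loss by projecting a negative power of $\cG$ instead.

\begin{lem}\label{compress}
For $p>1/2$, the compression of $W_t\cG^{-p}W_t^*$ to the $N$-particle sector lies between two positive multiples of $N^{-1/2}(\cN_+(t)+L)^{1/2-p}$. The constants depend only on $p$.
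\end{lem}

\begin{proof}
The operator $\cG^{-p}$ is comparable to $(\cN+L)^{-p}+N^{-p}$. The term $N^{-p}$ is harmless, since $\cN_++L\leq2N$ on the $N$-particle sector. In the factorization $\cF=\cF(\mathbb C\varphi_t)\otimes\cF(\varphi_t^\perp)$ we have $W_t\cN W_t^*=b^*b+\cN_+$, where $b=a(\varphi_t)-\sqrt N$. So, on the subspace $\cN_+=n$, the compression of $W_t(\cN+L)^{-p}W_t^*$ is the number
\[
c_n=\langle N-n|(b^*b+d)^{-p}|N-n\rangle,\qquad d=n+L\in[1,2N].
\]
Here $|k\rangle$ is the state with $k$ particles in the mode $\varphi_t$.

Let $e_z$, $z\in\mathbb C$, be the normalized coherent vectors of this mode, so that $|\langle e_z|k\rangle|^2=e^{-|z|^2}|z|^{2k}/k!$. The operator
\[
\pi^{-1}\int\big(|z-\sqrt N|^2+d\big)^{-p}|e_z\rangle\langle e_z|\,d^2z
\]
is a function of $b^*b$, by rotation invariance about $\sqrt N$. Its $k$-th eigenvalue is $\mathbb E(\xi_k+d)^{-p}$, where $\xi_k$ has density $\xi^ke^{-\xi}/k!$ on $(0,\infty)$. This is comparable to $(k+d)^{-p}$, by Jensen's inequality and the bound $\mathbb P(\xi_k<k/2)\leq e^{-ck}$. Also, for $R\geq0$ and $|\vartheta|\leq\pi$, the quantity $|Re^{i\vartheta}-\sqrt N|^2$ is comparable to $(R-\sqrt N)^2+N\vartheta^2$. Thus $c_n$ is comparable to
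\[
\mathbb E\int_{-\pi}^\pi\Big(\big(\sqrt{\xi_{N-n}}-\sqrt N\big)^2+N\vartheta^2+d\Big)^{-p}d\vartheta .
\]
Dropping the first term gives $c_n\lesssim N^{-1/2}d^{1/2-p}$. The reverse bound follows from Jensen's inequality, from $d\leq2N$, and from
\[
\mathbb E\big(\sqrt{\xi_{N-n}}-\sqrt N\big)^2\leq\frac{\mathbb E(\xi_{N-n}-N)^2}N=\frac{N-n+1+(n-1)^2}N\lesssim d .\qedhere
\]
\end{proof}

Apply Proposition \ref{fock-mom} with exponent $p=s+1/2$. Inversion reverses the order of positive invertible operators, so
\[
e^{it\mathbb H}W_t\cG^{-p}W_t^*e^{-it\mathbb H}\gtrsim W_0\cG^{-p}W_0^* .
\]
Compress to the $N$-particle sector, which is invariant under $e^{-it\mathbb H}$. By Lemma \ref{compress}, applied at times $t$ and $0$,
\[
e^{itH_N}(\cN_+(t)+L)^{-s}e^{-itH_N}\gtrsim(\cN_+(0)+L)^{-s}.
\]
A second inversion proves \eqref{moments}.

\subsection{Proof of Estimate (\ref{fock})}

Let $\nu=\lceil500LN^{\eta/2}\rceil$. If $\nu>\delta N$, then $L^{3/2}N^{-1/2+\eta}\gtrsim1$ and there is nothing to prove. Otherwise put $\Phi^B=U^B\Omega$. Proposition \ref{fock-mom} for $U^B$, with a large exponent $s$, gives
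\begin{align}\label{btail}
\sup_{[0,t]}\nm{\one_{[\nu/16,\infty)}\Phi^B}\lesssim(L/\nu)^{s/2}\lesssim N^{-1/2}.
\end{align}
Let $\Phi=U\Phi_0$ for an arbitrary unit vector $\Phi_0$. Let $\chi=1-f(\cN)$, with $f$ as in the proof of Proposition \ref{fock-mom}. Then
\[
\frac d{dt}\langle\Phi,\chi\Phi^B\rangle=i\langle\Phi,(\cH-\cH^B)\chi\Phi^B\rangle+i\langle\Phi,[\cH^B,\chi]\Phi^B\rangle,
\]
where
\[
\cH-\cH^B=\frac{\nu^{3/2}}{2\sqrt N}\big(O_1^*O_2+O_2^*O_1\big)+\frac{\nu^2}{2N}O_2^*O_2 .
\]
Only sectors in $[0,\nu/2]$ enter. Divide $[0,t]$ into boundedly many intervals with $\eps\leq\delta$, and apply \eqref{holder} and Proposition \ref{local} to both solutions. The time integral of the first term is $O(\nu^{3/2}N^{-1/2})$. By \eqref{comm}, the second term involves only sectors in $[\nu/8,\nu/2]$, so by \eqref{btail} its integral is $O(N^{-1/2}+e^{-\nu})$. Since $\Phi_0$ is arbitrary and $\chi\Omega=\Omega$, we conclude that
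\[
\nm{\chi\Phi^B(t)-U(t)\Omega}\lesssim\nu^{3/2}N^{-1/2}\lesssim L^{3/2}N^{-1/2+\eta}.
\]
By \eqref{btail} the cutoff $\chi$ can be removed. This proves \eqref{fock} and completes the proof of Theorem \ref{quant}.

\subsection{Uniform in Time Convergence to the NLS}

We prove Theorem \ref{main}. Fix a small $\eta>0$, and choose a normalized Schwartz function $\varphi_0$ with $\nm{\varphi_0-u_0}_2\leq\eta$. Let $\varphi$ solve \eqref{hartree} with $\ell=\ell_N$. By Lemma \ref{hartree-lem}(a), for all large $N$,
\[
\sup_t\nm{\varphi_t-u_t}_2\leq C\eta,\qquad\nm\varphi_{L^4(\rr\times\rr^2)}\leq\nm u_{L^4(\rr\times\rr^2)}+1 .
\]
Here and below $C$ depends on $u$ and $v$, but not on $\eta$. The hypothesis on $\ell_N$ gives $\sup_tL(t)=o(N)$. The hypothesis on $\Psi_N$ gives
\[
N^{-1}\langle\Psi_N,\cN_+(0)\Psi_N\rangle=1-\langle\varphi_0,\gamma^{(1)}_{N,0}\varphi_0\rangle\longrightarrow1-|\langle\varphi_0,u_0\rangle|^2\leq\eta^2 .
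\]
Hence \eqref{moments} with $s=1$ yields
\[
\limsup_{N\to\infty}\ \sup_t\ N^{-1}\langle\Psi_{N,t},\cN_+(t)\Psi_{N,t}\rangle\leq C\eta^2 .
\]
For a density matrix $\gamma$ and a unit vector $\psi$ one has $\Tr\big|\gamma-|\psi\rangle\langle\psi|\big|\leq2(1-\langle\psi,\gamma\psi\rangle)^{1/2}$. Moreover, by symmetry,
\[
1-\langle\varphi_t^{\otimes k},\gamma^{(k)}_{N,t}\varphi_t^{\otimes k}\rangle\leq\frac kN\langle\Psi_{N,t},\cN_+(t)\Psi_{N,t}\rangle .
\]
Combining these bounds, we arrive at
\[
\limsup_{N\to\infty}\ \sup_{t\in\rr}\ \Tr\Big|\gamma^{(k)}_{N,t}-|u_t\rangle\langle u_t|^{\otimes k}\Big|\leq Ck\eta .
\]
Letting $\eta\to0$ completes the proof.\qed

\end{document}
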